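# A jet transversality theorem for Bloch bands

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Thom's multijet transversality theorem for the band structure of periodic Schrödinger operators, in every dimension $d\ge2$ and for every space group, with or without time-reversal symmetry. It follows that for a generic periodic potential all band crossings obey the von Neumann–Wigner rule, and all critical points of all bands are nondegenerate. In dimension two the bands never touch. In dimension three they touch only at Weyl points. This proves the density assertion in a conjecture of Drouot. Its openness assertion is true band by band and false for all bands at once. The main step is a local theorem: if the Taylor coefficients of $V$ at one point are algebraically independent, then linearly independent eigenfunctions of $-\Delta+V$ are algebraically independent.

## 1. Introduction

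Let $d\ge2$. Let $\Gamma\subset\mathbb R^d$ be a lattice with dual lattice $\Gamma^*$, and put $\mathbb T=\mathbb R^d/\Gamma$ and $\mathbb B=\mathbb R^d/\Gamma^*$. Let $L^2_k$ be the space of locally square integrable functions with $f(x+\gamma)=e^{ik\cdot\gamma}f(x)$ for $\gamma\in\Gamma$. For a real periodic $V$, the eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$ of $H=-\Delta+V$ on $L^2_k$ are the band functions. Put
$$\Sigma_m=\{(k,\lambda)\in\mathbb B\times\mathbb R:\ \lambda\text{ is an eigenvalue of multiplicity }m\text{ on }L^2_k\}.$$
Near a point of $\Sigma_m$, the $m$ bands through that point are the eigenvalues of an analytic Hermitian $m\times m$ matrix $h(k)$, the *effective Hamiltonian* (see §3). We write $h^\circ$ for its traceless part. For $d=3$, a crossing is *conical*, or a Weyl point, if $m=2$ and $dh^\circ$ is invertible.

Since von Neumann–Wigner [NW], Herring [He] and van Hove [vH], band theory has assumed that for a typical crystal $h$ behaves like a generic matrix-valued function, constrained only by symmetry. We prove this assumption.

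### Previous results

- Colin de Verdière [C2] proved that for $d=2$ and each $N$, the first $N$ bands are Morse functions for generic $V$ in a $C^\infty$ neighbourhood of $0$ depending on $N$. For the general conjecture that band functions are generically Morse, see [DKS, §1.4] and [Ku, §5.9].
- At the edges of spectral gaps, Klopp–Ralston [KR] proved generic simplicity. For $d=2$, Filonov–Kachkovskiy [FK] proved that global band extrema are isolated, and Parnovski–Shterenberg [PS] obtained nondegeneracy by enlarging the period. The strongest result is due to Tao–Yang [TY]. For generic $V\in L^\infty$ and all $d\ge2$, they show that each gap edge is attained by one band, at finitely many points, with nondegenerate Hessian. Their theorem does not cover saddle points or crossings.
- Drouot [Dr] proved that generic three-parameter families of Hermitian *matrices* have only conical crossings. He conjectured [Dr, Conjecture 1] that the potentials in $C^\infty(\mathbb R^3/\mathbb Z^3)$ with only conical crossings form a dense open set. Lyman–Weinstein [LW] constructed Weyl points for certain magnetic operators and proved their stability.
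- Arnold's transversality hypothesis for multiple eigenvalues [Ar, C1] fails for some operators. For Laplace–Beltrami operators, Greilhuber–Kepplinger [GK] proved it outside a set of metrics of infinite codimension, by excluding quadratic relations within an eigenspace. Privat–Sigalotti [PrS] proved generic linear independence of the squares of Dirichlet eigenfunctions.

### New results

A property is *generic* if it holds on a residual set.

**Theorem 1.** *Let $X$ be one of the real spaces $C^j(\mathbb T)$, $0\le j\le\infty$, or $L^q(\mathbb T)$, $d<q\le\infty$. For generic $V\in X$ the following hold.*

**(a)** *If $2k\in\Gamma^*$, all eigenvalues on $L^2_k$ are simple.*

**(b)** *At every point of $\Sigma_m$, the map $h^\circ$ is a submersion into the traceless Hermitian matrices. Thus $\Sigma_m$ is an analytic manifold of dimension $d+1-m^2$, and is empty if $m^2>d+1$.*

**(c)** *The energy $\lambda$ is a Morse function on each $\Sigma_m$.*

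*Call its critical points, including all points of zero-dimensional strata, thresholds.*

**(d)** *If $(k,\lambda)$ and $(k',\lambda)$ are thresholds, then $k'=\pm k$ in $\mathbb B$.*

**(e)** *Only finitely many thresholds have energy in a given bounded interval.*

**(f)** *Each boundary point of the spectrum is attained at only one pair $\pm k$, by a simple eigenvalue with definite Hessian.*

Thus for $d=2$ every band is an analytic Morse function that touches no other band. For $d=3$ every crossing is a Weyl point. Part (f) recovers and sharpens the main theorem of [TY].

**Theorem 2.** *Let $\mathcal C_n\subset C^\infty(\mathbb R^3/\mathbb Z^3;\mathbb R)$ be the set of potentials for which all crossings of $\lambda_n$ and $\lambda_{n+1}$ are conical. Each $\mathcal C_n$ is open and dense, so $\mathcal C=\bigcap_n\mathcal C_n$ is a dense $G_\delta$. The set $\mathcal C$ is not open: it has no interior point with $\|V\|_\infty<1$.*

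The genericity statements are special cases of our main result, **Theorem 4** in §3. It treats jets of every order, at any finite number of points of the dispersion relation, for every space group and for families of operators. In §7 we give four further consequences.

The main difficulty is the following. A perturbation $W$ changes $h$ through the integrals $\int W\bar\psi_a\psi_b$, where the $\psi_a$ are Bloch waves. We must therefore exclude quadratic relations among Bloch waves and their $k$-derivatives, for all quasimomenta and energies at once. **Theorem 3** in §2 does this under a condition on the Taylor series of the coefficients at one point. The rest is perturbation theory and Sard's theorem, used as in Uhlenbeck [Uh].

## 2. Algebraic independence of eigenfunctions

Fix $x_0\in\mathbb R^d$ and a countable field $\mathbb F\subset\mathbb C$ containing $i$. For a finite tuple $c$ of smooth real functions, let $\mathbb F_n$ be the field generated over $\mathbb F$ by the Taylor coefficients of $c$ at $x_0$ of order $<n$.

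Call $c$ **transcendental** if, for some $n$, its Taylor coefficients of order $\ge n$ form an algebraically independent family over $\mathbb F_n$. The same then holds for all larger $n$.

**Theorem 3.** *Let $H=(-i\nabla-a)^2+V$, with $a,V$ smooth and real on a connected open set $\Omega\ni x_0$. Let $u_1,\dots,u_m$ be a basis of an $H$-invariant subspace of $C^\infty(\Omega;\mathbb C)$.*

**(i)** *If $a=0$ and $V$ is transcendental, then $u_1,\dots,u_m$ are algebraically independent over $\mathbb C$.*

**(ii)** *If $(a,V)$ is transcendental, then the $m^2$ products $\bar u_ju_l$ are linearly independent over $\mathbb C$.*

We linearize a putative relation by applying a derivation of the field $\mathbb C$. This is a classical device of differential algebra; compare [Ax]. We then eliminate the variation of $u$ and obtain a nontrivial differential equation for the variation of the coefficients. Transcendence makes such an equation impossible.

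Take $x_0=0$. Let $\mathcal O=\mathbb C[[x]]$, with maximal ideal $\mathfrak m$, and let $\mathcal D=\mathcal O[\partial_1,\dots,\partial_d]$. Principal symbols are defined by $\partial_j\mapsto\xi_j$. They lie in the integral domain $\mathcal O[\xi]$, so orders add under composition. We write $\circ$ for composition when a series is regarded as a multiplication operator.

An operator $T\in\mathcal D$ that annihilates $\mathfrak m^n$ is zero, because then $T\circ x_1^n=0$. A derivation of $\mathbb C$ acts on $\mathcal O$ coefficientwise, as a derivation commuting with every $\partial_j$.

**Lemma 2.1.** *Let $c$ be transcendental.*

**(a)** *Let $z\subset\mathbb C$ be finite. For all large $n$ and every tuple $\dot c$ with entries in $\mathfrak m^n$, there is a derivation $\delta$ of $\mathbb C$ that vanishes on $\mathbb F(z)$ and satisfies $\delta c=\dot c$.*

**(b)** *If the real tuples $c_1,\dots,c_J$ have Taylor coefficients in $\mathbb F$, then $c+\sum t_jc_j$ is transcendental for every $t\in\mathbb R^J$.*

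*Proof.* The transcendence degree of $\mathbb F_n(z)$ over $\mathbb F_n$ is nonincreasing in $n$, hence eventually constant. For large $n$ and $n'>n$, additivity of transcendence degree gives
$$\operatorname{trdeg}\big(\mathbb F_{n'}(z)/\mathbb F_n(z)\big)=\operatorname{trdeg}(\mathbb F_{n'}/\mathbb F_n).$$
So the coefficients of order $\ge n$ are algebraically independent over $\mathbb F_n(z)$. In characteristic zero, a derivation over a subfield can be prescribed arbitrarily on an algebraically independent family [La, VIII §5]. This proves (a).

For (b), take $z=\{t_1,\dots,t_J\}$. Each Taylor coefficient changes by an element of $\mathbb F(z)$. The new coefficients of order $<n$ thus lie in $\mathbb F_n(z)$, and the others remain independent over this field. ∎

The next lemma is the usual counting proof of the Ore property.

**Lemma 2.2.** *Let $\mathcal L$ be an $m\times m$ matrix over $\mathcal D$, equal to $\Delta\cdot I$ plus terms of order $\le1$. Let $\ell\in\mathcal O^m$ be a row. There are a row $S\in\mathcal D^m$ and a nonzero $R\in\mathcal D$ with $S\mathcal L=R\circ\ell$.*

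*Proof.* Restrict the map $(S,R)\mapsto S\mathcal L-R\circ\ell$ to operators of order $\le n$. It is a linear map between free left $\mathcal O$-modules of ranks $(m+1)\binom{n+d}{d}$ and $m\binom{n+2+d}{d}$. For large $n$ it has a nonzero kernel. If $R=0$, then $S\mathcal L=0$, and taking principal symbols gives $S=0$. ∎

**Lemma 2.3.** *Let $L\in\mathcal D$ equal $\Delta$ plus terms of order $\le1$. Let $u\in\mathcal O^m$ be a column with $\mathbb C$-linearly independent entries, such that $Lu=Au$ for a constant matrix $A$. Let $\ell\in\mathcal O^m$ be a nonzero row, and suppose that $S(L-A)=R\circ\ell$, where $R\ne0$ has order $N+2$ and principal symbol $\sigma_R$.*

*Then there is a least $r\ge0$ such that*
$$\chi(\xi):=\ell\,(\xi\cdot\partial)^ru\ne0\quad\text{in }\mathcal O[\xi].$$
*The scalar operators $S_\alpha=S\circ(\partial^\alpha u)$ have order at most $N-r+|\alpha|$. Their symbols $\sigma_\alpha$ of this order satisfy*
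$$|\xi|^{2r+2}\sigma_0=(-2)^r\sigma_R\,\chi,\qquad r|\xi|^{2r}\sigma_{e_j}=(-2)^{r-1}\sigma_R\,\partial_{\xi_j}\chi,\tag{1}$$
*where $|\xi|^2=\sum\xi_j^2$. In particular, $S_0\neq0$.*

*Proof.* Suppose that $\ell\,\partial^\alpha u=0$ for all $\alpha$. Taylor's formula gives $\ell(x)u(x+z)=0$ in $\mathbb C[[x,z]]$, hence $\ell(x)u(y)=0$. Linear independence then forces $\ell=0$. So $r$ exists.

Put $L^0=L-L(1)$. For any column $w\in\mathcal O^m$,
$$(L-A)\circ w=w\circ L^0+2\sum_j(\partial_jw)\circ\partial_j+\big((L-A)w\big).$$
For $w=\partial^\alpha u$, the last term is $[L,\partial^\alpha]u=\sum_{|\beta|\le|\alpha|}c_{\alpha\beta}\partial^\beta u$, with scalar coefficients $c_{\alpha\beta}\in\mathcal O$. Composing with $S$ on the left gives
$$S_\alpha L^0+2\sum_jS_{\alpha+e_j}\partial_j+\sum_{|\beta|\le|\alpha|}S_\beta\circ c_{\alpha\beta}=R\circ(\ell\,\partial^\alpha u).\tag{2}$$

The row $S$ has order $N$, so the order bound holds for $|\alpha|\ge r$. Suppose it fails for some $\alpha$. Choose $\alpha$ maximizing $\operatorname{ord}S_\alpha-|\alpha|$ and, subject to that, maximizing $|\alpha|$. Then $|\alpha|<r$, so the right side of (2) vanishes. But the first term on the left has strictly higher order than all the others. This contradiction proves the bound.

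Now take symbols of order $N-r+|\alpha|+2$ in (2):
$$|\xi|^2\sigma_\alpha=\sigma_R\,\ell\,\partial^\alpha u\quad(|\alpha|=r),\qquad |\xi|^2\sigma_\alpha=-2\sum_j\xi_j\sigma_{\alpha+e_j}\quad(|\alpha|<r).$$
Descending induction gives, for $|\alpha|\le r$,
$$|\xi|^{2(r+1-|\alpha|)}\sigma_\alpha=(-2)^{r-|\alpha|}\sigma_R\,\ell\,(\xi\cdot\partial)^{r-|\alpha|}\partial^\alpha u.$$
The cases $\alpha=0$ and $\alpha=e_j$ yield (1). ∎

*Proof of Theorem 3.* The elements of the span that vanish to infinite order at $x_0$ form an $H$-invariant subspace. If it were nonzero, it would contain an eigenfunction. This contradicts Aronszajn's theorem [Aro]: a solution of $|\Delta f|\le C(|f|+|\nabla f|)$ on a connected open set that has a zero of infinite order vanishes identically.

So the Taylor series of the $u_j$ are linearly independent, and we may work in $\mathcal O$. With $L=-H$ and $u=(u_1,\dots,u_m)^T$, we have $Lu=Au$ for a constant matrix $A$.

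**(i)** Suppose $P(u)=0$, with $P\neq0$ a polynomial of least degree. Then the row $\ell=(\nabla P)(u)$ is nonzero. Choose $S,R$ by Lemma 2.2 for $\mathcal L=L-A$.

For large $n$ and any $W\in\mathfrak m^n$, Lemma 2.1 gives a derivation with $\delta V=W$ that kills the entries of $A$ and the coefficients of $P$. Then $(L-A)\delta u=uW$ and $\ell\,\delta u=0$. Hence
$$S_0W=S(L-A)\delta u=R(\ell\,\delta u)=0.$$
Thus $S_0$ annihilates $\mathfrak m^n$, so $S_0=0$. This contradicts Lemma 2.3.

**(ii)** Here $L=\Delta-2ia\cdot\nabla-i\operatorname{div}a-(|a|^2+V)$. Put $u'=\bar u$, and obtain $L'$ from $L$ by replacing $a$ with $-a$. Then $L'u'=\bar Au'$.

Suppose $u'^TQu=0$ for a constant matrix $Q\ne0$. The rows $\ell=u'^TQ$ and $\ell'=u^TQ^T$ are nonzero. Lemma 2.2, applied to $\operatorname{diag}(L-A,L'-\bar A)$, gives a single $R\neq0$ with
$$S(L-A)=R\circ\ell,\qquad S'(L'-\bar A)=R\circ\ell'.$$
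Apply Lemma 2.3 to both identities, marking the second set of objects with primes.

Put $k_{\beta\alpha}=(\partial^\beta u')^TQ\,\partial^\alpha u$, so that $\partial_jk_{\beta\alpha}=k_{\beta+e_j,\alpha}+k_{\beta,\alpha+e_j}$. If all $k_{\beta\alpha}$ of total order $<n$ vanish, those of total order $n$ satisfy $k_{\beta\alpha}=(-1)^{|\beta|}k_{0,\alpha+\beta}$. By induction,
$$r'=r,\qquad\chi'=(-1)^r\chi.\tag{3}$$

For large $n$ and any $W,b_1,\dots,b_d\in\mathfrak m^n$, choose a derivation that kills $i,A,\bar A,Q$, with $\delta a=b$ and $\delta V=W-2a\cdot b$. Then
$$(L-A)\delta u=(W+2ib\cdot\nabla+i\operatorname{div}b)u.$$
The primed equation is the same with $-b$ in place of $b$. Since $\ell\,\delta u+\ell'\delta u'=0$, we get
$$(S_0+S_0')W+i\sum_j\big(2S_{e_j}-2S'_{e_j}+(S_0-S_0')\partial_j\big)b_j=0.$$
As $W$ and $b$ are arbitrary in $\mathfrak m^n$,
$$S_0'=-S_0,\qquad S_{e_j}-S'_{e_j}+S_0\partial_j=0.$$

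By (1) and (3), the first identity forces $r$ to be odd, and then $\sigma'_{e_j}=-\sigma_{e_j}$. The second identity gives $2\sigma_{e_j}+\xi_j\sigma_0=0$. By (1), this means
$$|\xi|^2\partial_{\xi_j}\chi=r\xi_j\chi\qquad(1\le j\le d).$$
Hence $\chi^2=f\cdot(|\xi|^2)^r$ for a nonzero $f$ in the fraction field of $\mathcal O$. This is impossible, because $r$ is odd and the polynomial $|\xi|^2$ is squarefree for $d\ge2$. ∎

## 3. The transversality theorem

**Symmetry classes.** Let $\mathsf C$ denote complex conjugation. Let $G$ be a subgroup of $\operatorname{Isom}(\mathbb R^d)\times\{1,\mathsf C\}$ that contains $\Gamma$ as a normal subgroup of finite index. It acts on functions by linear or antilinear maps. It acts on quasimomenta by $g\kappa=\pm O_g\kappa$, where $O_g$ is the orthogonal part of $g$ and the minus sign is used for antilinear $g$. Thus $gL^2_k=L^2_{gk}$.

Let $X_G$ be the linear space of smooth real $c=(a,V)$ such that $H=(-i\nabla-a)^2+V$ commutes with $G$. If $\mathsf C\in G$, then $a=0$ and we identify $c$ with $V$. The group $G=\Gamma\times\{1,\mathsf C\}$ gives all smooth periodic potentials. The group $G=\Gamma$ gives all smooth periodic pairs $(a,V)$.

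We allow $p\ge0$ parameters and put $\mathcal X=C^\infty(\mathbb R^p,X_G)$, with its Fréchet topology. For $c\in\mathcal X$ and $y=(s,\kappa)\in\mathbb R^{p+d}$, put
$$H(y)=(-i\nabla+\kappa-a_s)^2+V_s,\qquad gy=(s,g\kappa).$$
Then $gH(y)g^{-1}=H(gy)$. Multiplication by $e^{i\kappa\cdot x}$ identifies $H(y)$ on $L^2_k$ with $H(s,0)$ on $L^2_{k+\kappa}$.

**Types and levels.** A *type* $\tau$ consists of a quasimomentum $k^*$ and a representation $\rho$ on $\mathbb C^m$ of the stabilizer $K\subset G$ of $k^*\in\mathbb B$. The operator $\rho(g)$ is unitary or antiunitary according as $g$ is. Put
$$Y_\tau=\{y\in\mathbb R^{p+d}: gy=y\text{ for all }g\in K\}.$$
A *level of type $\tau$* is a pair $(y,\lambda)$, with $y=(s,\kappa)\in Y_\tau$, such that:

- the stabilizer of $k^*+\kappa\in\mathbb B$ is exactly $K$;
- the representation of $K$ on $\ker(H(y)-\lambda)\subset L^2_{k^*}$ is isomorphic to $\rho$.

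It represents the point $(s,k^*+\kappa,\lambda)$ of the dispersion relation. Two levels are *inequivalent* if these points lie in different $G$-orbits.

**Effective Hamiltonians.** Given a level $(y,\lambda)$, let $P(y')$ be the spectral projector of $H(y')$ onto the eigenvalues near $\lambda$, for $y'\in\mathbb R^{p+d}$ near $y$. A *frame* is a smooth family of unitary maps $U(y'):\mathbb C^m\to\operatorname{ran}P(y')$ with $gU(y')=U(gy')\rho(g)$ for $g\in K$. Any equivariant unitary map $U_0$ onto the eigenspace gives a frame
$$U=PU_0\,(U_0^*PU_0)^{-1/2}.\tag{4}$$
The effective Hamiltonian is $h=U^*HU$.

Fix $r\ge0$. Let $\mathcal P_\tau$ be the space of polynomials $M$ of degree $\le r$ on $\mathbb R^{p+d}$, with Hermitian $m\times m$ values, such that
$$M(g\eta)=\rho(g)M(\eta)\rho(g)^{-1}\qquad(g\in K).\tag{5}$$
For $y'\in Y_\tau$, the Taylor polynomial $j^rh(y')$ of $\eta\mapsto h(y'+\eta)$ lies in $\mathcal P_\tau$. A *gauge transformation* sends $M$ to the Taylor polynomial of $\theta^*M\theta$, where $\theta$ is a smooth $U(m)$-valued germ at $0$ satisfying (5).

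**Theorem 4.** *Fix $G,p,r$ and types $\tau_1,\dots,\tau_l$. Let $Z$ be a submanifold of $\prod_i(Y_{\tau_i}\times\mathcal P_{\tau_i})$. Assume that $Z$ is invariant under gauge transformations in each factor, and that on $Z$ all constant terms are scalar matrices.*

*Then generic $c\in\mathcal X$ has the following property. Whenever $(y_i,\lambda_i)$ are pairwise inequivalent levels of types $\tau_i$, the map*
$$(y'_1,\dots,y'_l)\longmapsto\big(y_i',\,j^rh_i(y_i')\big)_{i=1}^l,\qquad y_i'\in Y_{\tau_i},\tag{6}$$
*is transversal to $Z$ at $(y_1,\dots,y_l)$.*

*If $G=\Gamma\times\{1,\mathsf C\}$, $p=0$ and $Z$ is analytic, the same holds generically in each space $X$ of Theorem 1.*

Two frames differ by a gauge germ, so the conclusion does not depend on the frames. The assumption on constant terms reflects the fact that $h_i(y_i)=\lambda_iI$.

We will often use the following consequence.

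**Avoidance principle.** *Let $Z_0\subset\prod_i\mathcal P_{\tau_i}$ be a gauge-invariant semialgebraic set with scalar constant terms and codimension greater than $\sum_i\dim Y_{\tau_i}$. Generically, no tuple of inequivalent levels has its jets in $Z_0$.*

Indeed, remove from $Z_0$ the points near which it is an analytic submanifold of top dimension, and repeat. This partitions $Z_0$ into finitely many gauge-invariant analytic submanifolds. For each of them, transversality of (6) means disjointness.

## 4. Proof of Theorem 4

### 4.1. Transcendental families are dense

Choose a small ball, with centre $x_0$, whose images under the distinct isometries occurring in $G$ are disjoint. Let $c_1,c_2,\dots\in X_G$ be the averages over $G/\Gamma$ of the elements of the real trigonometric basis of $C^\infty(\mathbb T;\mathbb R^{d+1})$. Let $\mathbb F$ be generated by $i$ and their Taylor coefficients at $x_0$.

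By Borel's lemma, we can prescribe any real Taylor series at $x_0$ with functions supported in the ball. Extending them by symmetry gives a transcendental $c_*\in X_G$.

The families $c_*+\sum_{j\le J}f_j(s)c_j$, with $J<\infty$ and $f_j$ smooth and real, are dense in $\mathcal X$: truncate a Fourier series and average it. By Lemma 2.1(b), *every* member of such a family is transcendental.

### 4.2. Every equivariant jet can be produced

Fix a transcendental $c\in X_G$. Let $I$ be a finite $G$-invariant set of points $(k_i,\lambda_i)$ of its dispersion relation, with eigenspaces $E_i\subset L^2_{k_i}$. Define $U_i(\kappa):E_i\to L^2_{k_i}$ near $\kappa=0$ by (4), with $U_0$ the inclusion. This construction is canonical, so
$$gU_i(\kappa)=U_{gi}(g\kappa)\,g\qquad(g\in G).$$

Let $\mathcal Q$ be the space of tuples $(M_i)_{i\in I}$, where $M_i(\kappa)$ is a polynomial of degree $\le r$ with values in the Hermitian operators on $E_i$. The finite group $G/\Gamma$ acts on $\mathcal Q$ by $(gM)_{gi}(g\kappa)=gM_i(\kappa)g^{-1}$. The map
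$$\Lambda:C^\infty(\mathbb T;\mathbb R)\to\mathcal Q,\qquad\Lambda(W)=\big(j^r(U_i^*WU_i)(0)\big)_{i\in I},$$
is equivariant.

**Proposition 4.1.** *The map $\Lambda$ sends the $G$-invariant potentials onto the $G$-invariant elements of $\mathcal Q$.*

*Proof.* For $e\in E_i$, expand the Bloch wave in powers of $\kappa$:
$$\psi_e(\kappa):=e^{i\kappa\cdot x}U_i(\kappa)e=\sum_\alpha\kappa^\alpha\psi_{e,\alpha}.$$
The coefficients are smooth functions on $\mathbb R^d$. Let $\mathcal E$ be the span of those with $i\in I$ and $|\alpha|\le r$. Since $H\psi_e(\kappa)=\psi_{h_i(\kappa)e}(\kappa)$, the space $\mathcal E$ is $H$-invariant.

As $e$ runs through bases of the $E_i$, these $\psi_{e,\alpha}$ form a basis of $\mathcal E$. To see this, note that
$$\psi_{e,\alpha}=\frac{(ix)^\alpha}{\alpha!}e+\sum_{|\beta|<|\alpha|}x^\beta f_\beta,\qquad f_\beta\in L^2_{k_i}.$$
The sum of the spaces $x^\beta L^2_k$, over all $\beta$ and $k\in\mathbb B$, is direct: replace $x$ by $x+\gamma$ and use the linear independence of exponential monomials on $\Gamma$. In a vanishing linear combination, the terms of highest degree would therefore give a linear relation among the basis vectors with a given $k$. There is no such relation, since eigenspaces for different eigenvalues are independent.

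For a Hermitian form $B$ on $\mathcal E$, define $\Theta(B)\in\mathcal Q$ by
$$\langle e,\Theta(B)_i(\kappa)e'\rangle=\sum_{|\alpha+\beta|\le r}\kappa^{\alpha+\beta}B(\psi_{e,\alpha},\psi_{e',\beta}),\qquad e,e'\in E_i.$$
The map $\Theta$ is onto. Indeed, given $M_i=\sum_\alpha M_{i,\alpha}\kappa^\alpha$, set
$$B(\psi_{e,0},\psi_{e',0})=\langle e,M_{i,0}e'\rangle,\qquad B(\psi_{e,0},\psi_{e',\alpha})=B(\psi_{e,\alpha},\psi_{e',0})=\tfrac12\langle e,M_{i,\alpha}e'\rangle\quad(\alpha\ne0),$$
and let all other matrix entries of $B$ vanish.

For $w\in C_c^\infty(\mathbb R^d;\mathbb R)$, put $B_w(f,f')=\int w\bar ff'$. Each product $\overline{\psi_e(\kappa)}\psi_{e'}(\kappa)$ with $e,e'\in E_i$ is periodic. Hence
$$\Theta(B_w)=\Lambda(W),\qquad W=\sum_{\gamma\in\Gamma}w(\cdot+\gamma).$$

Suppose $\mathsf C\notin G$. By Theorem 3(ii), no nonzero linear functional on Hermitian forms annihilates all $B_w$. So every Hermitian form is some $B_w$, and $\Lambda$ is onto $\mathcal Q$.

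Suppose $\mathsf C\in G$. Then $\overline{\psi_{e,\alpha}}=(-1)^{|\alpha|}\psi_{\bar e,\alpha}$. Thus $\mathcal E$ has a basis of real functions, and $\Theta$ intertwines the action of $\mathsf C$ on $\mathcal Q$ with the involution $(\mathsf CB)(f,f')=\overline{B(\bar f,\bar f')}$. In a real basis, the invariant forms are the real symmetric matrices. By Theorem 3(i), each of them is some $B_w$. An equivariant surjection maps invariants onto invariants, so the range of $\Lambda$ contains all $\mathsf C$-invariant elements of $\mathcal Q$.

In both cases every $G$-invariant element is $\Lambda(W)$ for some $W$. Averaging $W$ over $G/\Gamma$ finishes the proof. ∎

**Corollary 4.2.** *Suppose every member of $c\in\mathcal X$ is transcendental. Let $(y_i,\lambda_i)$ be pairwise inequivalent levels with frames $U_i$. Then*
$$W\longmapsto\big(j^r(U_i^*WU_i)(y_i)\big)_i$$
*maps the smooth families $W(s,x)$ of $G$-invariant real potentials onto $\prod_i\mathcal P_{\tau_i}$.*

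*Proof.* By using cutoffs in $s$, we may assume that all levels have the same parameter $s_0$. Let $I$ be the union of their orbits. An invariant element of $\mathcal Q$ amounts to one polynomial for each orbit, equivariant under the stabilizer. Changing frames does not affect surjectivity. Neither does multiplication by $e^{i\kappa_i\cdot x}$, which changes the action of the stabilizer only by scalar phases. So Proposition 4.1 gives surjectivity on jets in $\kappa$ at $s=s_0$.

Now take $W=(s-s_0)^\nu W_\nu(x)$. The coefficient of $(s-s_0)^\nu$ in the jet can be prescribed arbitrarily, and all other terms have higher degree in $s-s_0$. Descending induction on $|\nu|$ gives the result. ∎

### 4.3. The Sard argument

Consider a configuration consisting of $c\in\mathcal X$ and inequivalent levels $(y_i,\lambda_i)$ of the given types. Fix small intervals around the $\lambda_i$ and use their spectral projectors in (4). This defines the map (6) as a function $\Phi(\mathbf y,c)$ on a neighbourhood $\mathcal N\times\mathcal U\subset\prod_iY_{\tau_i}\times\mathcal X$. It is continuous together with its $\mathbf y$-derivatives, and smooth when $c$ ranges over a finite-dimensional affine space.

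Since $G/\Gamma$ is finite, we can choose the intervals and the neighbourhood so that stabilizers do not change and inequivalence persists. Then $\Phi(\mathbf y,c)\in Z$ implies that $\mathbf y$ carries inequivalent levels of the given types. The space of configurations is second countable, so countably many such charts cover all configurations.

Fix a chart and compact sets $\mathcal N'\subset\mathcal N$ and $Z'\subset Z$. Let $\mathcal B$ be the set of $c\in\mathcal U$ for which transversality fails at some $\mathbf y\in\mathcal N'$ with $\Phi(\mathbf y,c)\in Z'$. This set is closed in $\mathcal U$. It suffices to show that its interior is empty.

Otherwise, by §4.1, its interior contains a family $c$ all of whose members are transcendental. Differentiating $h=U^*HU$ along $V+tW$ gives
$$\dot h=U^*WU+[h,\omega],\qquad\omega=U^*\dot U.\tag{7}$$
The matrix $\omega$ is skew-Hermitian and equivariant. So the jet of $[h,\omega]$ is tangent to the gauge orbit, and hence to $Z$ at points of $Z$. By Corollary 4.2, variations of the potential span the normal space of $Z$ at every point of the compact set
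$$T=\{\mathbf y\in\mathcal N':\Phi(\mathbf y,c)\in Z'\}.$$
Thus there are finitely many $W_j$ such that $(\mathbf y,t)\mapsto\Phi(\mathbf y,c+\sum t_jW_j)$ is transversal to $Z$ on a neighbourhood of $T\times\{0\}$.

For small $t$, this neighbourhood contains every point of $\mathcal N'\times\{t\}$ that is mapped to $Z'$. The parametric transversality theorem now gives $c+\sum t_jW_j\notin\mathcal B$ for almost every small $t$. This contradiction proves the theorem for $\mathcal X$.

### 4.4. Rough potentials

Let $G=\Gamma\times\{1,\mathsf C\}$ and $p=0$, and let $Z$ be analytic. Choose $d<q<\infty$ so that $X$ embeds continuously and densely in $L^q$.

Multiplication by $V\in L^q$ is compact from $H^2$ to $L^2$. So the charts of §4.3 exist over $L^q$, and $\Phi$ is real analytic there. Smooth transcendental potentials are dense in $L^q$, so §4.3 applies, and the exceptional set is meagre in $L^q$.

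Write $Z$ locally as the zero set of an analytic submersion $\zeta$, and put $F=\zeta\circ\Phi$. Transversality fails exactly at the zeros of the analytic function $|F|^2+\det(d_{\mathbf y}F\,d_{\mathbf y}F^T)$. The following lemma therefore completes the proof of Theorem 4.

**Lemma 4.3.** *Let $f$ be real analytic on an open set $O\subset\mathbb R^n\times L^q$. If the projection of $f^{-1}(0)$ has empty interior in $L^q$, then it meets $X$ in a meagre subset of $X$.*

*Proof.* By separability of $L^q$, we may assume that $O$ is a product of balls. We use induction on $n$.

Let $n=0$. The zero set is closed in the convex set $O\cap X$. If it had an interior point in $X$, analyticity along segments would give $f=0$ on $O\cap X$. By density $f=0$ on $O$, contrary to the hypothesis.

Let $n\ge1$. The potentials $V$ with $f(\cdot,V)\equiv0$ are covered by the case $n=0$, applied to $f(y_0,\cdot)$ for a fixed $y_0$. At any other zero of $f$, some derivative $g=\partial_y^\alpha f$ satisfies $g=0$ and $\partial_{y_j}g\ne0$ for some $j$. By the analytic implicit function theorem, these zeros are covered by countably many analytic graphs $y_j=\phi(y',V)$, with $y'\in\mathbb R^{n-1}$. Apply the induction hypothesis to the restriction of $f$ to each graph. ∎

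## 5. Proof of Theorem 1

Take $G=\Gamma\times\{1,\mathsf C\}$ and $p=0$. Countably many types cover the dispersion relation.

- *Ordinary types* cover the points with $2k\notin\Gamma^*$. Here $K=\Gamma$, $Y=\mathbb R^d$, and (5) imposes no condition.
- *Special types* cover the points with $2k\in\Gamma^*$. Here $Y=\{0\}$, and (5) reads $M(-\kappa)=\overline{M(\kappa)}$.

Write a 1-jet as $M_0+M_1$, with $M_1$ linear in $\kappa$. If $M_0$ is scalar, gauge transformations act on it by constant unitary conjugation. For $m=1$ they act trivially on all jets. So all the sets used below are gauge invariant.

**(a)** For $m\ge2$, scalar matrices have positive codimension among real symmetric matrices. Apply the avoidance principle to the special types.

**(b)** Apply Theorem 4 to the ordinary types, with $r=0$ and $Z=Y\times\mathbb RI$. At special points the statement follows from (a).

**(c)** At a special point the band is simple and even, so the point is critical. Degenerate Hessians have codimension one and are avoided.

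For an ordinary type with $m^2\le d+1$, let
$$Z_m=\{M_0\text{ is scalar},\ M_1^\circ\text{ is onto the traceless Hermitian matrices},\ \operatorname{tr}M_1=0\text{ on }\ker M_1^\circ\}.$$
This is an analytic submanifold of codimension $(m^2-1)+(d+1-m^2)=d$. By (b), a point of $\Sigma_m$ is a threshold exactly when $j^1h\in Z_m$.

Near a threshold, choose coordinates $(z,t)$ on $\mathbb B$ with $z=h^\circ$. Then $h=z+\mu(z,t)I$, and $\Sigma_m$ is the graph of $\mu$ over $\{z=0\}$. Local defining equations for $Z_m$ pull back under $j^1h$ to $(z,\partial_t\mu)$. Transversality to $Z_m$ therefore means that $\partial_t^2\mu$ is invertible.

**(d)** For a level of either kind, being a threshold is a condition of codimension $\dim Y$ that leaves the energy free. Two inequivalent thresholds with equal energies thus satisfy a condition of codimension $\dim Y_1+\dim Y_2+1$, which is avoided.

**(e)** For an ordinary type with $m\ge2$, consider the 1-jets with $M_0$ scalar and $\operatorname{tr}(BM_1)\equiv0$ for some nonzero singular Hermitian matrix $B$. Singular Hermitian matrices of norm one form a semialgebraic set of dimension $m^2-2$. Each imposes $d$ linear conditions on $M_1$. These jets therefore have codimension at least
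$$(m^2-1)+d-(m^2-2)=d+1,$$
and are generically avoided.

Suppose that distinct thresholds $(k_n,\mu_n)\in\Sigma_{m'}$ converge to $(k,\lambda)\in\Sigma_m$. Then $m\ge m'$, and $m=m'$ is excluded by (c). So $m>m'$, and $k$ is ordinary by (a).

Let $h$ be the effective Hamiltonian at $(k,\lambda)$, and let $\pi_n$ project onto $\ker(h(k_n)-\mu_n)$. By first-order perturbation theory, as in (7), the differential of the effective Hamiltonian at $(k_n,\mu_n)$ is the compression $\pi_n\,dh(k_n)\,\pi_n$. At a threshold this map is not onto the Hermitian operators on $\operatorname{ran}\pi_n$. So there is a Hermitian $B_n=\pi_nB_n\pi_n$ of norm one with $\operatorname{tr}(B_n\,dh(k_n))=0$.

A limit point $B$ of the $B_n$ is nonzero, has rank at most $m'<m$, and satisfies $\operatorname{tr}(B\,dh(k))=0$. We have just excluded this. So thresholds do not accumulate, and (e) follows by compactness.

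**(f)** Suppose $dh(k)v$ has an eigenvalue $\mu\neq0$ for some $v$. Then $h(k+tv)$ has an eigenvalue branch $\lambda+t\mu+O(t^2)$, so $\lambda$ is interior to the spectrum. Hence $dh(k)=0$ whenever $\lambda$ is a boundary point. By (b) the eigenvalue is simple, and the point is a threshold. Now use (c) and (d). ∎

## 6. Proof of Theorem 2

**Each $\mathcal C_n$ is open and dense.** Density follows from Theorem 1(b). For openness, let $V_j\to V\in\mathcal C_n$, and let $k_j\to k$ be crossings of the $n$-th and $(n+1)$-st bands of $V_j$. Then $k$ is a crossing for $V$, so it is conical. The $2\times2$ effective Hamiltonian given by (4) depends continuously on the potential in the $C^1$ topology. So the crossing at $k_j$ is conical for large $j$. Compactness of $\mathbb B$ gives openness.

Drouot's Definition 2 also requires the other eigenvalues at a crossing to be simple. This is generic as well, by Theorem 4: two crossings at the same quasimomentum impose nine conditions on six variables.

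**The set $\mathcal C$ is not open.** A double eigenvalue at $k=0$ is never conical. Indeed, $h(-\kappa)=\overline{h(\kappa)}$ forces $dh(0)$ to take values in the one-dimensional space of imaginary Hermitian $2\times2$ matrices. Given $V$ with $\|V\|_\infty<1$, we create such an eigenvalue by a $C^\infty$-small perturbation.

Let $V^{(j)}$ be the average of $V$ over $x_j$. Let $\mu_j$ be the lowest eigenvalue of $-\Delta+V^{(j)}$ on the two-torus. It is simple, with a real normalized eigenfunction $\varphi_j$. Adding $t\cos2\pi(x_2+x_3)$ to $V$ changes only $V^{(1)}$. The resulting $\mu_1(t)$ is analytic and tends to $-\infty$ as $t\to\infty$. After a small perturbation we may thus assume $\mu_1\notin\{\mu_2,\mu_3\}$.

Let $R=2\pi\,2^\nu$, with $\nu\to\infty$. Descent modulo $4$ shows that $n_1^2+n_2^2+n_3^2=4^\nu$ has exactly six integer solutions. The spectrum of $-\Delta$ on $L^2_0$ lies in $4\pi^2\mathbb Z$. So $H$ has exactly six eigenvalues in $(R^2-3,R^2+3)$.

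Fix $N\ge2$. We have $e^{-iRx_1}(H-R^2)e^{iRx_1}=H-2iR\partial_1$. Starting from $f_0=\varphi_1$ and $\epsilon_0=\mu_1$, solve recursively
$$2i\partial_1f_{n+1}=Hf_n-\sum_{j=0}^n\epsilon_jf_{n-j}$$
in smooth periodic functions. This requires the right side to have zero average in $x_1$, which holds for $n=0$. For $n\ge1$, we may choose $\epsilon_n$ and add a function $g(x_2,x_3)$ to $f_n$. The requirement then prescribes $(-\Delta+V^{(1)}-\mu_1)g-\epsilon_n\varphi_1$. It can be met because $\mu_1$ is simple.

Put $\psi=e^{iRx_1}\sum_{n\le N}R^{-n}f_n$ and $\epsilon=\sum_{n<N}R^{-n}\epsilon_n$. Then
$$\|(H-R^2-\epsilon)\psi\|=O(R^{-N}).$$
By self-adjointness we may replace $\epsilon$ by its real part. The functions $\psi$ and $\bar\psi$ are asymptotically orthonormal. So $H$ has two eigenvalues within $O(R^{-N})$ of $R^2+\epsilon$.

The same construction in the other two directions shows that the remaining four eigenvalues are $R^2+\mu_2+o(1)$ and $R^2+\mu_3+o(1)$. Our pair is therefore separated from the rest of the spectrum by a gap independent of $R$. Its spectral subspace has a real orthonormal basis that is $o(1)$-close in $L^2$ to $\sqrt2\varphi_1\cos Rx_1$ and $\sqrt2\varphi_1\sin Rx_1$.

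For $z\in\mathbb R^2$, add the potential $W_z=2z_1\cos2Rx_1+2z_2\sin2Rx_1$. At $k=0$, formula (4) gives a real symmetric effective Hamiltonian for the pair, with
$$h^\circ(z)=\begin{pmatrix}z_1&z_2\\ z_2&-z_1\end{pmatrix}+O(R^{-N})+o(1)|z|+O(|z|^2).$$
The last error is uniform in $R$ because the gap is. Identify real traceless symmetric matrices with $\mathbb R^2$. For large $R$, the map $z\mapsto z-h^\circ(z)$ sends the disc $|z|\le R^{1-N}$ into itself. By Brouwer's theorem, $h^\circ(z)=0$ for some $z$ in this disc.

Then $V+W_z$ has a double eigenvalue at $k=0$, and $\|W_z\|_{C^{N-2}}=O(1/R)$. Since $N$ is arbitrary, $V$ is not an interior point of $\mathcal C$. ∎

## 7. Further consequences

All coefficients in this section are smooth.

**Corollary 5.**

**(i)** *Fix any $G$ and any $k^*$. For generic $c\in X_G$, every eigenspace of $H$ on $L^2_{k^*}$ is an irreducible representation of the stabilizer of $k^*$.*

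**(ii)** *For a generic even potential in dimension $2$ or $3$, all eigenvalues have multiplicity at most two. For $d=2$, all crossings are conical (Dirac) points. For $d=3$, consecutive bands cross along finitely many disjoint smooth closed curves, and separate linearly in the normal directions.*

**(iii)** *For a generic path $s\mapsto(a_s,V_s)$ of periodic magnetic Schrödinger operators on $\mathbb R^2$, all crossings are conical in $(s,k)$. The same holds in $k$ for a generic periodic pair $(a,V)$ on $\mathbb R^3$.*

**(iv)** *For a generic periodic potential on $\mathbb R^2$ and every $\chi\in C_c^\infty(\mathbb R)$,*
$$\|e^{-itH}\chi(H)\|_{L^1\to L^\infty}\le C_{V,\chi}(1+|t|)^{-3/4}.$$

Part (ii) is the picture predicted by Herring [He] for crystals with an inversion centre. Part (iii) is the analogue, for differential operators, of Drouot's theorem on paths of tight-binding Hamiltonians. Part (iv) uses jets of order four.

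*Proof.* **(i)** If $\rho$ is reducible, the projector onto a subrepresentation is a nonscalar equivariant Hermitian matrix. So for $r=0$, the submanifold $Z=\{0\}\times\mathbb RI$ has codimension greater than $\dim Y$ and is avoided. Only countably many classes $\rho$ can occur, since $\Gamma$ acts by a fixed character and $K/\Gamma$ is finite.

**(ii)** Let $G$ be generated by $\Gamma$, $\mathsf C$ and the inversion $\mathsf I$. If $2k\in\Gamma^*$, then $\Gamma$ acts by signs, and $\mathsf C$ and $\mathsf I$ are commuting involutions. The irreducible representations are then one-dimensional, so the eigenvalues are simple by (i).

At all other points, $K$ is generated by $\Gamma$ and the antiunitary involution $\mathsf{CI}$. Thus $Y=\mathbb R^d$, and in a suitable basis (5) says that $M$ is real symmetric. Scalar matrices have codimension $2$ if $m=2$, and at least $5$ if $m\ge3$. Apply Theorem 4 with $r=0$, and note that the crossing set of two consecutive bands is compact.

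**(iii)** Take $G=\Gamma$, $p+d=3$, $r=0$ and $Z=Y\times\mathbb RI$, which has codimension $m^2-1$.

**(iv)** By Theorem 1, we may assume that all bands are simple and have nondegenerate Hessians at special points. At ordinary points, vanishing of the Hessian has codimension three and is avoided.

Fix three linear coordinate systems whose first axes are $e_1$, $e_2$ and $e_1+e_2$. For a band $\lambda$ and a point $k^0$, one of them satisfies $\partial_1^2\lambda(k^0)\neq0$. For $v$ near $v^0=\nabla\lambda(k^0)$, solve $\partial_1\lambda(k)=v_1$ for $k_1$. Let $\phi_v(k_2)$ be the resulting value of $\lambda(k)-v\cdot k$.

For $j=2,3,4$, the derivative $\phi_{v^0}^{(j)}(k_2^0)$ equals $\partial_2^j\lambda(k^0)$ plus a rational function of those derivatives of order $\le j$ that involve $\partial_1$. At ordinary points, simultaneous vanishing of these three numbers thus has codimension three and is avoided. At special points the second derivative is nonzero. So generically one of the three is always nonzero.

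By the Floquet formula and a partition of unity, the kernel of $e^{-itH}\chi(H)$ is a finite sum of integrals
$$\int e^{-it(\lambda(k)-v\cdot k)}A(k,x,x')\,dk,\qquad v=(x-x')/t.$$
Each amplitude is supported near some $k^0$, and its $k$-derivatives are bounded uniformly in $x,x'$. This gives the bound for $|t|\le1$.

Let $|t|\ge1$. If $v$ is away from $v^0$, integrate by parts. If $v$ is near $v^0$, stationary phase in $k_1$ gives $|t|^{-1/2}$ times an integral with phase $\phi_v$, up to an error $O(|t|^{-3/2})$. Van der Corput's lemma [St, Ch. VIII, §1.2] bounds this integral by $C|t|^{-1/j}$ when $|\phi_v^{(j)}|$ is bounded below and $j\ge2$. This holds for some $j\le4$, which proves the estimate. ∎
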